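\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\Af}{\mathbf{A}}
\newcommand{\C}{\mathrm{Cl}^{+}}
\newcommand{\Norm}{\mathrm{N}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{theorem}{Theorem}
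\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{hyp}{Hypothesis Z}

\title{A bias in the $16$-rank of class groups\\ and the conjecture of Cohn and Lagarias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cohn and Lagarias conjectured that the $2^j$-rank of the narrow class group of $\Q(\sqrt{dp})$ is determined by the Artin symbol of the prime $p$ in a fixed number field. We disprove the analogous conjecture over $\FF_q(t)$ for $j=4$, for every odd $q$ and every non-square $d$. The cause is a bias of Kummer type, which we establish unconditionally over both $\Q$ and $\FF_q(t)$: over the primes of norm at most $X$, the $16$-rank has a correlation of size $X^{5/8-\epsilon}$ with some Hecke character. Over $\Q$, a governing field for a single non-square $d$ would therefore force Hecke $L$-functions to vanish in every half-plane $\Re s>5/8-\epsilon$. So would a field governing the solvability of $x^2-2py^2=-1$.
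\end{abstract}

\section{Introduction}
A function of a prime $p$ has a \emph{governing field} if, for all but finitely many $p$, it depends only on the Artin symbol of $p$ in a fixed finite Galois extension. In \cite{CL1,CL2}, Cohn and Lagarias conjectured that the $2^j$-rank of the narrow class group of $\Q(\sqrt{dp})$ has a governing field for all $d$ and $j$. Stevenhagen \cite{Ste} proved this for $j\le3$. For $j=4$ and $d=-1$, Koymans and Milovic \cite{KM1} expressed the rank through the spin of a prime ideal, and this led them to doubt the conjecture. In this paper we find an obstruction to governing fields that is present for every non-square $d$.

Throughout, $k$ is either $\Q$ or $\FF_q(t)$ with $q$ odd, and $\OO$ is $\Z$ or $\FF_q[t]$. Primes of $\OO$ are positive or monic, and $k_\infty$ is the completion of $k$ at infinity. We fix a squarefree $d\in\OO$. The narrow class group $\C(dp)$ is the group of fractional ideals of $k(\sqrt{dp})$ modulo the principal ideals $(\gamma)$ for which the norm of $\gamma$ is a square in $k_\infty$. For $k=\Q$ this is the usual narrow class group. For $k=\FF_q(t)$ and $\deg dp$ odd, it is $J(\FF_q)\times\Z/2\Z$, where $J$ is the Jacobian of the curve $y^2=d(t)p(t)$. As usual, $\rk_{2^j}A=\dim_{\FF_2}2^{j-1}A/2^jA$. Put
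\[
e(p)=\begin{cases}\phantom{-}1&\text{if }\rk_{16}\C(dp)\ge1,\\-1&\text{if }\rk_{16}\C(dp)=0,\end{cases}
\qquad\qquad L_d=k\bigl(\sqrt c:\ c\in\OO,\ c\mid 2d\bigr).
\]
Hecke characters are unitary and may have infinite order. Conductor always means analytic conductor. Our first result is unconditional.

\begin{theorem}\label{tBias}
Suppose that $d$ is not a square, and fix a finite set $T$ of primes of $L_d$. There is a constant $C$ with the following property. For every $\epsilon>0$ and all sufficiently large $X$, there is a Hecke character $\chi$ of $L_d$, of conductor at most $X^C$ and ramified at a prime outside $T$, such that
\[
\Bigl|\sum_{\Norm\pp\le X}e(p)\chi(\pp)\Bigr|\ge X^{\frac58-\epsilon}.
\]
Here $\pp$ runs over the primes of $L_d$ of degree one over $k$, and $p$ is the prime below $\pp$.
\end{theorem}

If the $e(p)$ were independent random signs, all these sums would almost surely be $O(X^{1/2+\epsilon})$. The Riemann Hypothesis gives the same bound for a function with a governing field, once $T$ contains the primes above those that ramify in this field. The following weaker statement is enough for our purposes.

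\begin{hyp}
For every finite separable extension $L/k$ there is a $\theta<5/8$ such that no Hecke $L$-function of $L$ vanishes in the half-plane $\Re s>\theta$.
\end{hyp}

For $k=\FF_q(t)$ this is a theorem of Weil \cite{Weil}, with $\theta=1/2$. For $k=\Q$ it is open and follows from the Generalized Riemann Hypothesis.

\begin{theorem}\label{tMain}
Let $k=\FF_q(t)$, or let $k=\Q$ and assume Hypothesis Z. Let $N/k$ be a finite Galois extension, and let $p_0\nmid 2d$ be a prime, unramified in $N$, with $\rk_8\C(dp_0)\ge1$. Among the primes $p$ having the same Artin symbol in $N/k$ as $p_0$, those with $\rk_{16}\C(dp)=0$ have positive lower density, and so do those with $\rk_{16}\C(dp)\ge1$.
\end{theorem}

Thus a Chebotarev condition determines the $16$-rank only when it forces the $8$-rank to vanish.

\begin{corollary}\label{cFF}
Let $q$ be odd, and let $d\in\FF_q[t]$ be squarefree and not a square. Then $\rk_{16}\C(dp)$ has no governing field, even if a set of primes of density zero is disregarded. If $\deg d$ is odd, the same holds for the $16$-rank of $J(\FF_q)$.
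\end{corollary}

\begin{corollary}\label{cQ}
Let $d\neq1$ be a squarefree integer. If $\rk_{16}\C(dp)$ has a governing field, even up to a set of density zero, then there is a number field whose Hecke $L$-functions have zeros in $\Re s>5/8-\epsilon$ for every $\epsilon>0$.
\end{corollary}

Finally, we give an application to the real quadratic fields studied in \cite{KM1}.

\begin{theorem}\label{tPell}
Let $k=\Q$ and assume Hypothesis Z. Then neither the solvability of $x^2-2py^2=-1$ over $\Z$ nor the $8$-rank of the ordinary class group of $\Q(\sqrt{2p})$ has a governing field, even up to a set of density zero.
\end{theorem}

\section{Discussion of results}

\subsection{Governing fields for the $16$-rank}
The density of the primes with a given $16$-rank has been found in several families, by Milovic \cite{Mil}, Koymans and Milovic \cite{KM1,KM2}, Koymans \cite{Koy} and Piccolo \cite{Pic}. These papers apply Vinogradov's method to spin symbols, following \cite{FI,FIMR}. It was observed in \cite{KM1} that a governing field would turn the resulting power saving into a power saving in a case of Chebotarev's theorem. This is no contradiction, since such savings are expected. Corollary \ref{cQ} shows that a governing field would in fact produce zeros far from the critical line.

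The closest earlier result is in \cite{KM3}. There Koymans and Milovic rule out a governing field for the $16$-rank in the family $\Q(\sqrt{-p})$, assuming Conjecture $C_n$ of \cite{FIMR} for all $n$. That conjecture concerns character sums over arbitrary intervals of length the $n$th root of the modulus. It is open for $n\geq4$ and is not known to follow from the Generalized Riemann Hypothesis. The value of $n$ that they need grows with the degree of the supposed governing field. In our argument the exponent $5/8$ is independent of this degree, of $d$ and of $q$. This uniformity is what allows Weil's theorem to settle the problem over every $\FF_q(t)$ of odd characteristic.

\subsection{The method}
We use no sums of type I or II. The analytic input is Proposition \ref{pIneq}, an inequality for arbitrary coefficients. It says that a sequence which correlates with the Kubota symbol of a quadratic extension must correlate with a Hecke character well beyond the square-root level. Its proof combines two known ideas. The first is that passing from a divisor of a determinant to the complementary divisor produces two Kubota symbols. Friedlander and Iwaniec \cite{FI} use this, and the underlying identity goes back to Kubota \cite{Kub}. The second is to bound a mean square from below by its principal characters and to compare it with a dual mean square. This comes from the work of Dunn and Radziwi\l\l\ \cite{DR} on the bias of cubic Gauss sums.

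The algebraic input is Proposition \ref{pAlg}, which identifies each value of the pairing that controls the $16$-rank with a single Kubota symbol. The papers cited above rely on explicit criteria for particular $d$. We compare instead the residues of the two symbols in codimension two, which treats all $d$ and both ground fields at once.

\subsection{What remains open}
We do not disprove the conjecture of Cohn and Lagarias over $\Q$ unconditionally. The zero-free half-planes recently announced for characters of finite order \cite{OAI,Liu} have abscissa close to $7/8$, which is not enough. We also prove nothing about the distribution of the $32$-rank, or about Stevenhagen's conjectured density $1/3$ for the equation $x^2-2py^2=-1$.

\section{Preliminaries}
Places of $k$ are denoted by $\ell$. For an extension $L/k$ we write $L_\ell=L\otimes k_\ell$ and $L_S=\prod_{\ell\in S}L_\ell$, and we let $\OO_L$ be the integral closure of $\OO$ in $L$. We write $\Norm$ for the absolute norm. Let $S_1$ consist of $\infty$ and the primes dividing $2d$. Implied constants may depend on $\epsilon$ and on all fixed data.

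\subsection{Genus theory}\label{sGenus}
Let $p\notin S_1$, and put $n=dp$, $E=k(\sqrt n)$ and $A=\C(dp)$. We write $A$ and its dual $A^\vee$ additively. The group $A$ is the quotient of the id\`ele class group of $E$ by the local units at the finite places and by the elements of $E_\infty^\times$ of square norm. Ideals of $\OO$ are trivial in $A$, so conjugation acts on $A$ as $-1$.

Let $S_0$ consist of $\infty$ and the primes in $S_1$ that ramify in $E$. Let $B$ be the group of classes $b\in k^\times/k^{\times2}$ that are norms from $E$ and have even valuation outside $S_0$. For $b\in B$, take an id\`ele of $E$ supported on $S_0$ that has valuation $\ord_\ell b$ at each finite $\ell\in S_0$ and norm in $bk_\infty^{\times2}$ at $\infty$. Its class $t_b\in A[2]$ depends only on $b$.

\begin{lemma}\label{lGenus}
\begin{enumerate}
\item[(a)] The group $A[2]$ is generated by the images of the $E_\ell^\times$ with $\ell\in S_0$.
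\item[(b)] The map $b\mapsto t_b$ is a homomorphism from $B$ onto $A[2]\cap2A$. If $\gamma\in E$ has norm in $bk^{\times2}$, then $t_b=2\cc(\gamma)$, where
\[
\cc(\gamma)=\sum_{\ell=\fl\bar\fl\ \mathrm{split}}\tfrac12\bigl(\ord_\fl\gamma-\ord_{\bar\fl}\gamma\bigr)[\fl]\in A .
\]
\item[(c)] A character of $A$ of order $2$ cuts out $E(\sqrt a)$ for an $S_1$-unit $a$, unique up to squares. We call it $\chi_a$. If $2\psi=\chi_a$ with $\psi\in A^\vee$, then $a$ is a square modulo $p$, and $\psi$ cuts out $E(\sqrt a,\sqrt\xi)$ for some $\xi\in k(\sqrt a)$ with norm in $ank^{\times2}$. The valuation of $\xi$ is even outside $S_1\cup\{p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) These images are killed by $2$. Conversely, let $\aaa^2=(\gamma)$, where the norm of $\gamma$ is a square in $k_\infty$. A unit of $\OO$ that is a square in $k_\infty$ is a square in $\OO$. Hence $\gamma\bar\gamma=m^2$ for a generator $m\in k$ of $\aaa\bar\aaa$. Write $\gamma/m=\delta/\bar\delta$. Then $\aaa\delta^{-1}$ is invariant under conjugation, so it is a product of ramified primes and an ideal of $\OO$. Principal ideals lie in the image of $E_\infty^\times$, and the ideal $(\sqrt n)$ lets us eliminate the prime above $p$.

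(b) The formula says that the principal id\`ele $\gamma$ is trivial in $A$. For surjectivity, represent a class in $A[2]\cap2A$ by an id\`ele $j$ supported on $S_0$. Then $j$ is the product of some $\gamma\in E^\times$, the square of an id\`ele, and an id\`ele that is a unit at the finite places and has square norm at $\infty$. Taking norms shows that $b=\gamma\bar\gamma$ lies in $B$ and that the class of $j$ is $t_b$.

(c) The field cut out by a character of $A$ is Galois over $k$. An inertia group at $p$ is generated by an involution that is non-trivial on $E$ and acts by inversion. The Galois group is therefore $(\Z/2\Z)^2$ for a character of order $2$, and dihedral for one of order $4$. This gives the shape of the fields. The claims on valuations hold because these fields are unramified over $E$, and because $a$ may be multiplied by $n$. Finally, $2\psi$ kills the prime above $p$, so $a$ is a square modulo $p$.
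\end{proof}

With the convention $\chi_1=0$, define
\[
U(p)=\{a:\chi_a\in4A^\vee\},\qquad V(p)=\{b\in B:t_b\in4A\}.
\]
By Lemma \ref{lGenus} we have $2^{\rk_8A}=|U(p)|\le|V(p)|$. For $a\in U(p)$ and $b\in V(p)$, write $t_b=4c$, and let $\langle a,b\rangle_p\in\{\pm1\}$ be the value of $\chi_a$ at $c$. This is well defined and bilinear, since $\chi_a$ kills $A[4]$. The left kernel consists of the $a$ for which $\chi_a$ kills $A[8]$, so it has $2^{\rk_{16}A}$ elements. Hence
\begin{equation}\label{eRank}
2^{\rk_{16}A}=\frac1{|V(p)|}\sum_{a\in U(p)}\sum_{b\in V(p)}\langle a,b\rangle_p .
\end{equation}
By Lemma \ref{lGenus}(a), we have $a\in U(p)$ exactly when $\chi_a=2\psi$ for some $\psi:A\to\Z/4\Z$ that is locally trivial at $S_0$. For such a $\psi$, and $\gamma$ as in Lemma \ref{lGenus}(b), we have
\begin{equation}\label{ePair}
\langle a,b\rangle_p=i^{\,\psi(\cc(\gamma))},
\end{equation}
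because $2c-\cc(\gamma)\in A[2]$.

\begin{lemma}\label{lEight}
If $d$ is not a square, there is a finite Galois extension $N_d/k$ containing $L_d$ such that $\rk_8\C(dp)\ge1$ for every $p\notin S_1$ that splits completely in $N_d$.
\end{lemma}

\begin{proof}
By class field theory we can choose $N_d$ so that, for each such $p$, some $\pi\in k(\sqrt d)$ is a square at all places above $S_1$ and generates, away from $S_1$, a prime above $p$. The norm of $\pi$ lies in $pk^{\times2}$. The field $k(\sqrt d,\sqrt p,\sqrt\pi)$ is then cyclic of degree $4$ over $E$, unramified over $E$, and split at the places of $E$ above $S_1$. So $d\in U(p)$.
\end{proof}

\subsection{The Kubota symbol}\label{sKubota}
Let $F/k$ be finite and separable, and let $K=F(\sqrt a)$ be a quadratic extension. Let $S\supseteq S_1$ be a finite set of places of $k$ outside which $a$ is a unit. For $w=u+v\sqrt a$ with $u,v\in F$, we write $\bar w=u-v\sqrt a$ and $\im w=v$. Call $w$ \emph{primitive} if $u\ne0$ and $u,v$ are coprime $S$-integers. The Kubota symbol of a primitive $w$ is
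\[
\kappa(w)=\prod_{\qq\mid u}\leg v\qq^{\ord_\qq u},
\]
where $\qq$ runs over the primes of $F$ outside $S$.

\begin{lemma}\label{lKubota}
Let $w=u+v\sqrt a$ and $w'=u'+v'\sqrt a$ be primitive, with $\Delta=uv'-u'v\ne0$. Suppose that $uu'$ is a square at all places above $S$. Let $\dd$ be the part of $(\Delta)$ prime to $S$, and define $\lambda\in(\OO_F/\dd)^\times$ by $w'\equiv\lambda w\bmod\dd$. Then
\[
\kappa(w)\kappa(w')=\leg\lambda\dd .
\]
\end{lemma}

\begin{proof}
Consider the product of Hilbert symbols $h=(uu',\Delta)(u,-u')$. It is trivial at the places above $S$, since $(u,-u)=1$. Let $\qq$ be a prime outside $S$, and let $i,j,m$ be the valuations of $u,u',\Delta$ at $\qq$. By Hilbert reciprocity it suffices to show that
\[
h_\qq=\leg v\qq^i\leg{v'}\qq^j\leg\lambda\qq^m,
\]
where a factor with exponent $0$ is omitted.

If $i=j=0$, this holds because $\lambda\equiv u'/u$. If $i>0=j$, then $\Delta\equiv-u'v$ is a unit and $h_\qq=(v/\qq)^i$. If $j>0=i$, then $\Delta\equiv uv'$ is a unit and $h_\qq=(v'/\qq)^j$. If $i,j>0$, then $v,v'$ are units and $\lambda\equiv v'/v$. Put $s=u/v$ and $s'=u'/v'$, so that $\Delta=vv'(s-s')$. The Steinberg relation for $s'/s$ gives $(ss',s-s')(s,-s')=1$. Expanding $h_\qq$ now leaves $(s,v)(s',v')(vv',s-s')$, as required.
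\end{proof}

\subsection{Residues of Brauer classes}
We use three standard facts. All fields here have characteristic different from $2$.
\begin{enumerate}
\item[(B1)] For an affine space $\Af$ over $k$, the complex of residue maps
\[
\Br(k(\Af))[4]\to\bigoplus_{\operatorname{codim}P=1}H^1(k(P),\Z/4\Z)\to\bigoplus_{\operatorname{codim}P=2}H^0(k(P),\mu_4^{\otimes-1})
\]
is exact. This is a case of homotopy invariance \cite[Proposition 8.6]{Rost}.
\item[(B2)] Let $R$ be a regular henselian local ring with finite residue field of odd order. A $4$-torsion Brauer class of its fraction field with no residues in codimension one is zero. Indeed, by purity it lies in $\Br(R)=0$; see \cite[Sections 3.4 and 3.7]{CTS}.
\item[(B3)] Over a field, a class in $\Br(\mathbb G_m)[4]$ is the sum of a constant class and a cyclic class $(\chi,x)$, where $x$ is the coordinate and $\chi$ is a constant character with $4\chi=0$. This follows from Faddeev's sequence \cite[Section 1.5]{CTS}. In particular, the class takes the same value at all fourth powers.
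\end{enumerate}

\subsection{Prime elements and Hecke characters}\label{sCell}
Let $L/k$ be finite and separable, and let the finite set $S\supseteq S_1$ contain the primes that ramify in $L$. A \emph{cell} is a compact neighbourhood $\Omega$ of a point $\beta_*\in L_S^\times$. Let $H$ be a large real number if $k=\Q$. If $k=\FF_q(t)$, let $H=t^m$, where $m$ is a large multiple of a fixed integer divisible by $4$. We let $H$ act on $L_S$ through the factor $L_\infty$.

Let $\BB$ be the set of $\beta\in L^\times\cap H\Omega$ whose divisor outside $S$ is a single prime $\pp$, of degree one over $k$. We write $p$ for the prime below $\pp$. Each $p$ arises from $O(1)$ elements $\beta$. Given a large $X$, we choose $H$ so that $X\ll\Norm\pp\le X$ throughout $\BB$. Fix a non-zero function $\Phi:L_S^\times\to[0,1]$ supported in $\Omega$, smooth in the archimedean variables and locally constant in the others. The equidistribution of primes in the id\`ele class group (see \cite[Chapter XV]{Lang}, and \cite{Weil} for function fields) gives
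\begin{equation}\label{eCount}
\sum_{\beta\in\BB}\Phi(\beta/H)\gg\frac X{\log X}.
\end{equation}

\begin{lemma}\label{lHecke}
Let $\mm$ be an ideal of $\OO_L$ prime to $S$ and to all $\beta\in\BB$, with $\Norm\mm\le X^{O(1)}$. Let $\varphi$ be a non-trivial character of $(\OO_L/\mm)^\times$, and let $\omega$ be a unitary character of $L_S^\times$ of conductor $X^{O(1)}$. For any function $g$ on the primes of degree one with $|g|\le1$, we have
\[
\sum_{\beta\in\BB}\Phi(\beta/H)g(\pp)\varphi(\beta)\omega(\beta)\ll\log X+\sup_\chi\Bigl|\sum_{\Norm\pp\le X}g(\pp)\chi(\pp)\Bigr|,
\]
where $\chi$ runs over the Hecke characters of $L$ of conductor $X^{O(1)}$ that ramify at a prime outside $S$.
\end{lemma}

\begin{proof}
For an id\`ele $j$ that is a unit outside $S$, put $\Theta(j)=\Phi(j_S/H)\omega(j_S)\varphi(j\bmod\mm)$. Put $\Theta(j)=0$ otherwise. Let $\varpi_\pp$ be a uniformizer at a prime $\pp\nmid\mm$ outside $S$. The coefficient of $g(\pp)$ in our sum is
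\[
\sum_{\beta\in L^\times}\Theta(\beta\varpi_\pp^{-1})=\int\widehat\Theta(\chi)\overline{\chi(\pp)}\,d\chi
\]
by Poisson summation, the integral being over all Hecke characters. The transform $\widehat\Theta$ is supported on the $\chi$ that agree with $\varphi$ on the local units outside $S$. These $\chi$ ramify outside $S$, and they form a coset of a fixed group. On this coset $|\widehat\Theta|$ is a translate of the rapidly decreasing function $|\widehat\Phi|$. So $\int|\widehat\Theta|\ll1$, and the characters whose conductor exceeds a suitable power of $X$ contribute $O(X^{-2})$. Now sum over $\Norm\pp\le X$. The primes in $S$ or dividing $\mm$ account for the term $\log X$.
\end{proof}

\section{An inequality for the Kubota symbol}
We keep the notation of Sections \ref{sKubota} and \ref{sCell}, and suppose that $F\subset K\subseteq L$. To $\beta$ we attach
\[
w=\Norm_{L/K}\beta=u+v\sqrt a .
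\]
Assume that the value of $u$ at $\beta_*$ is invertible in $F_S$. We shrink $\Omega$ around $\beta_*$ as needed. Then $uu'$ is a square above $S$ for any $\beta,\beta'\in\BB$. Away from $S$, the elements $w$ and $\bar w$ generate distinct primes of norm $\asymp X$. So $w$ is primitive and $v\ne0$. Both $u$ and $v$ lie in a fixed fractional ideal, and in a box containing $O(X^{1/2})$ of its points.

For an ideal $\qq$ of $\OO_F$ prime to $S$, let $\Psi_\qq$ be the set of characters of $(\OO_K/\qq\OO_K)^\times$ whose restriction to $(\OO_F/\qq)^\times$ is $\leg\cdot\qq$. We have $(\Norm\qq)^{1-\epsilon}\ll|\Psi_\qq|\ll(\Norm\qq)^{1+\epsilon}$. The set $\Psi_\qq$ contains the trivial character exactly when $\qq$ is a square.

\begin{prop}\label{pIneq}
There is a constant $C$ such that the following holds. Let $\alpha_\beta$ be complex numbers with $|\alpha_\beta|\le1$, and put
\[
M=\sup\Bigl|\sum_{\beta\in\BB}\alpha_\beta\varphi(w)\omega(w)\Bigr| .
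\]
The supremum is over the non-trivial $\varphi\in\Psi_\qq$ with $\Norm\qq\le X^{3/4}$, and over the unitary characters $\omega$ of $K_S^\times$ of conductor at most $X^C$. Then, for $X^{1/3}\le R\le X^{1/2}$,
\[
\Bigl|\sum_{\beta\in\BB}\alpha_\beta\kappa(w)\Bigr|^2\ll X^\epsilon\bigl(RX^{3/2}+R^{-1/2}XM^2\bigr).
\]
\end{prop}

\begin{proof}
All ideals in this proof are prime to $S$. Put $P_\qq(w,w')=\leg\lambda\qq$ if $w'\equiv\lambda w\bmod\qq$ for some $\lambda\in(\OO_F/\qq)^\times$, and $P_\qq(w,w')=0$ otherwise. If $\Norm\qq\le X^{3/4}$, then $w$ and $w'$ are prime to $\qq$, and orthogonality gives
\begin{equation}\label{eOrth}
P_\qq(w,w')=\frac1{|\Psi_\qq|}\sum_{\varphi\in\Psi_\qq}\overline{\varphi(w)}\varphi(w').
\end{equation}
Fix a smooth function $W\ge0$ with compact support in $(0,\infty)$, equal to $1$ on $[1,C_0]$ for a large constant $C_0$. We estimate
\[
\Sigma=\sum_\kk W\Bigl(\frac{\Norm\kk}R\Bigr)\sum_{\beta,\beta'\in\BB}\overline{\alpha_\beta}\alpha_{\beta'}\,\kappa(w)\kappa(w')P_\kk(w,w')
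\]
in two ways.

\medskip\noindent\emph{Step 1: positivity.} By \eqref{eOrth}, the inner sum is the mean of $|\sum_\beta\alpha_\beta\kappa(w)\varphi(w)|^2$ over $\varphi\in\Psi_\kk$. There are $\gg R^{1/2}$ squares $\kk$ with $W(\Norm\kk/R)=1$. Keeping only these, and only the trivial character, we get
\begin{equation}\label{eLower}
\Sigma\gg R^{-1/2}X^{-\epsilon}\Bigl|\sum_{\beta\in\BB}\alpha_\beta\kappa(w)\Bigr|^2 .
\end{equation}

\medskip\noindent\emph{Step 2: complementary divisors.} Let $\Delta$ and $\dd$ be as in Lemma \ref{lKubota}. If $\Delta=0$, then $w'/w\in F$, so $\beta$ and $\beta'$ belong to the same prime $p$. These pairs contribute $O(RX)$ to $\Sigma$.

If $\Delta\ne0$, then $\Norm\dd\ll X$, and $P_\kk(w,w')\ne0$ exactly when $\kk\mid\dd$. In that case Lemma \ref{lKubota} gives $\kappa(w)\kappa(w')P_\kk(w,w')=P_{\dd/\kk}(w,w')$. Therefore
\begin{equation}\label{eDual}
\Sigma=\sum_{\Norm\qq\ll X/R}\ \sum_{\substack{\beta,\beta'\in\BB\\ \Delta\ne0}}\overline{\alpha_\beta}\alpha_{\beta'}\,W\Bigl(\frac{\Norm\dd}{R\,\Norm\qq}\Bigr)P_\qq(w,w')+O(RX).
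\end{equation}
Insert \eqref{eOrth}. Let $\Sigma_0$ be the contribution of the trivial characters, and $\Sigma_1$ that of the others.

\medskip\noindent\emph{Step 3: the trivial characters.} Only squares $\qq$ with $\Norm\qq\asymp\Norm\dd/R$ occur in $\Sigma_0$, so
\[
\Sigma_0\ll X^\epsilon R^{1/2}\sum_{\Delta\ne0}(\Norm\dd)^{-1/2},
\]
the sum being over pairs $\beta,\beta'$. A given $\dd$ arises from $O(X^\epsilon)$ values of $\Delta$, since two such values differ by an $S$-unit of height $X^{O(1)}$. A given $\Delta$ arises from $O(X^{1+\epsilon})$ pairs: there are $O(X)$ choices of $u$ and $v'$, and then the divisor bound applies to $u'v=uv'-\Delta\ne0$. Summing over $\Norm\dd\ll X$, we obtain
\begin{equation}\label{eS0}
\Sigma_0\ll R^{1/2}X^{3/2+\epsilon}.
\end{equation}

\medskip\noindent\emph{Step 4: the other characters.} We must separate $w$ from $w'$ in the weight. Mellin inversion gives $W(x)=\int\widehat W(\tau)x^{i\tau}d\tau$ with $\widehat W$ rapidly decreasing, and we may discard the range $|\tau|>X$. Put $y=w'/w$, which lies in a small fixed neighbourhood of $1$ in $K_S^\times$. We have $\Delta=w\bar w\im y$, so the product formula gives
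\[
\Norm\dd=\prod_\fv|w\bar w|_\fv\,|\im y|_\fv ,
\]
where $\fv$ runs over the places of $F$ above $S$. Since $\Norm\dd\ge1$, we have $|\im y|_\fv\ge X^{-C_1}$ for each $\fv$ whenever $\Delta\ne0$, with $C_1$ constant.

We claim that for each $\fv$ there is a function on $K_\fv^\times$ with the following properties. Near $1$, it equals $|\im y|_\fv^{i\tau}$ if $|\im y|_\fv\ge X^{-C_1}$, and it vanishes if $\im y=0$. Its Fourier transform has $L^1$-norm $\ll(1+|\tau|)^{O(1)}\log X$. The characters of conductor above a suitable fixed power of $X$ contribute $O(X^{-10})$ to this norm.

If $\fv$ is non-archimedean, we work in a small compact open subgroup. Inside it, each condition $|\im y|_\fv\le\delta$ defines an open subgroup. The indicator function of this subgroup is an average of characters of conductor $\ll\delta^{-O(1)}$. A combination of $O(\log X)$ such indicator functions, with bounded coefficients, has the required properties.

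If $\fv$ is archimedean, write $y=\exp(\rho+\vartheta\sqrt a)$ with small $\rho,\vartheta\in F_\fv$. Then $\im y$ is $\vartheta$ times a smooth non-vanishing function. Apply a fixed smooth cutoff in $\rho$ and a smooth dyadic partition in $|\vartheta|$, and keep the $O(\log X)$ pieces that are needed. Let $\rho^*$ and $\vartheta^*$ be the dual variables. By partial integration, the piece $|\vartheta|\asymp\delta$ has Fourier transform
\[
\ll_j(1+|\tau|)^{2j}\,\delta^{[F_\fv:\mathbb R]}\,(1+|\rho^*|)^{-j}(1+\delta|\vartheta^*|)^{-j}
\]
for every $j$. This proves the claim.

Up to a negligible error, the weight in \eqref{eDual}, including the condition $\Delta\ne0$, is therefore an integral of products $\overline{\omega(w)}\omega'(w')$. Here $\omega$ and $\omega'$ are unitary characters of $K_S^\times$ of conductor at most $X^C$, and the measure has total variation $O(X^\epsilon)$, uniformly in $\qq$. For each non-trivial $\varphi$ the sum over $\beta,\beta'$ now factors, and it is at most $M^2$. Hence
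\begin{equation}\label{eS1}
\Sigma_1\ll X^{1+\epsilon}R^{-1}M^2+1 .
\end{equation}
The proposition follows from \eqref{eLower}--\eqref{eS1}.
\end{proof}

\section{The $16$-rank in terms of Kubota symbols}\label{sAlg}
Let $N/k$ be a finite Galois extension containing $L_d$, and let $p_0\notin S_1$ be unramified in $N$. Choose a prime of $N$ above $p_0$. Let $\sigma$ be its Frobenius element, let $L$ be the fixed field of $\sigma$, and let $\pp_0$ be the prime of $L$ below it. Then $\pp_0$ has degree one, and $L$ contains the square root of each $S_1$-unit that is a square modulo $p_0$. Put $n_0=dp_0$, $U=U(p_0)$ and $V=V(p_0)$.

Call $\beta\in L^\times$ \emph{admissible} if
\begin{itemize}
\item $\beta\OO_L=\pp\pp_0^{-1}$, where $\pp$ is a prime of degree one above some $p\notin S_1\cup\{p_0\}$;
\item $\Norm_{L/k}\beta=p/p_0$, and $\beta$ is a square at all places above $S_1$.
\end{itemize}
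Let $\Af$ be the affine space underlying the $k$-vector space $L$. We also use $\beta$ for a variable point of $\Af$.

\subsection{Moving characters from $p_0$ to $p$}\label{sMove}
Let $\psi_0$ be a character of $\C(dp_0)$ of order $4$, and let $a$ and $\xi_0$ be as in Lemma \ref{lGenus}(c). Then $\sqrt a\in L$, and the norm of $\xi_0$ is $c^2an_0$ for some $c\in k^\times$. Exactly one of the two primes of $k(\sqrt a)$ above $p_0$ occurs in $\xi_0$ to an odd power. Replacing $\xi_0$ by $n_0\xi_0$ if necessary, we arrange that it is the prime below $\pp_0$. Write
\[
\xi=\xi_0\,\Norm_{L/k(\sqrt a)}\beta=\xi_1+\xi_2\sqrt a,
\]
where $\xi_1$ and $\xi_2$ are polynomials on $\Af$. Over the variety $\Af'=\{(\beta,\nu):\nu^2=n_0\Norm_{L/k}\beta\ne0\}$, the equations
\begin{equation}\label{eTorsor}
s^2=a,\qquad r^2=\xi_1+\xi_2s
\end{equation}
define a $\Z/4\Z$-torsor, with generator $(s,r)\mapsto(-s,cs\nu/r)$. Its fibre at $(1,\sqrt{n_0})$ gives $\psi_0$, for a suitable sign of $c$.

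Let $\beta$ be admissible, and put $n=dp$ and $E=k(\sqrt n)$. The fibre at $(\beta,\sqrt n)$ gives a Hecke character $\psi$ of $E$ with values in $\Z/4\Z$. Outside $S_1$, the element $\xi$ has odd valuation only at the prime below $\pp$. So the field $E(\sqrt a,\sqrt\xi)$ is unramified over $k$ outside $S_1\cup\{p\}$, and it has ramification index $2$ at $p$. Thus $\psi$ is unramified outside $S_1$.

At $\ell\in S_1$, write $\xi=\xi_0\delta^2$ with $\delta\in k(\sqrt a)_\ell$. The substitution $\sqrt n=\sqrt{n_0}\,\delta\bar\delta$, $r=r_0\delta$ identifies $E_\ell$ with $k(\sqrt{n_0})_\ell$, and it identifies the two torsors. So $\psi$ is a character of $\C(dp)$ with $2\psi=\chi_a$, and it has the same local components at $S_1$ as $\psi_0$.

\begin{lemma}\label{lConst}
If $\beta$ is admissible, then $U(p)=U$ and $V(p)=V$.
\end{lemma}

\begin{proof}
The quotient $p/p_0$ is a square at the places in $S_1$. By Hilbert reciprocity, $p$ and $p_0$ therefore have the same quadratic residues among the $S_1$-units, and the same group $B$. The same $a$ occur in the characters $\chi_a$, with the same local components at $S_1$. The construction above moves characters of order $4$ from $p_0$ to $p$, preserving $a$ and the components at $S_1$. With $\beta^{-1}$ in place of $\beta$, it moves them from $p$ to $p_0$.

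Now $a\in U(p)$ exactly when $\chi_a=2\psi$ with $\psi$ locally trivial at $S_0$. Also $b\in V(p)$ exactly when every character of order dividing $4$ kills $t_b$, which is represented by an id\`ele supported on $S_0$. Both conditions are preserved.
\end{proof}

\subsection{Comparison of residues}
Let $a\in U$ and $b\in V$ be non-trivial. Both are $S_1$-units and squares modulo $p_0$, so
\[
F=k(\sqrt{ab})\ \subset\ K=F(\sqrt a)\ \subseteq\ L .
\]
The extension $K/F$ is quadratic, and $F=k$ if $a=b$. Write $w=\Norm_{L/K}\beta=u+v\sqrt a$, and let $\kappa_{a,b}(\beta)=\kappa(w)$.

\begin{prop}\label{pAlg}
For every sufficiently large finite set $S$, there are a point $\beta_*\in L_S^\times$ and signs $\varepsilon_{a,b}$ such that the following holds for all sufficiently small cells around $\beta_*$. Every $\beta\in\BB$ is admissible, the prime $p$ has the same Artin symbol in $N/k$ as $p_0$, and
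\[
\langle a,b\rangle_p=\varepsilon_{a,b}\,\kappa_{a,b}(\beta)
\]
for all non-trivial $a\in U$ and $b\in V$. Moreover, for each such pair, the value of $u$ at $\beta_*$ is invertible in $F_S$.
\end{prop}

\begin{proof}
There are finitely many pairs $(a,b)$, and the conditions that we impose on $S$ and $\beta_*$ can be met for all of them at once. So we fix one pair. Choose $\psi_0$ locally trivial at $S_0$ with $2\psi_0=\chi_a$, and form the torsor \eqref{eTorsor}. Since $b$ is a norm from $k(\sqrt{n_0})$, there is an $\eta_0\in k(\sqrt b)$ of norm $n_0$. Define homogeneous polynomials $x$ and $z$ on $\Af$ by
\[
x+z\sqrt b=\eta_0\,\Norm_{L/k(\sqrt b)}\beta,\qquad\text{so that}\qquad x^2-bz^2=n_0\Norm_{L/k}\beta .
\]

\medskip\noindent\emph{Step 1: a Brauer class.} Let $Z\subset\Af$ be the divisor $z=0$. Where $x\ne0$, it maps to $\Af'$ by $\nu=-x$. Pulling back \eqref{eTorsor} gives a class $c_Z\in H^1(k(Z),\Z/4\Z)$. On the divisor $u=0$ of $\Af_F$, the function $v$ defines a class with values in $2\Z/4\Z$. Let $c_D$ be its push-forward to $\Af$. It is supported on the divisor $D$ given by $\Norm_{F/k}u=0$.

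We claim that $c_Z+c_D$ has no residues in codimension two. This can be checked over a separable closure of $k$. There $\Af$ has coordinates $\beta_i$ indexed by the embeddings $i$ of $L$. Put $s_a(i)=i(\sqrt a)/\sqrt a$, and define $s_b(i)$ in the same way. The equation of $Z$ becomes
\[
\prod_{s_b(i)=1}\beta_i=\text{const}\cdot\prod_{s_b(j)=-1}\beta_j ,
\]
and $c_Z$ becomes the quadratic class of the monomial $\prod_{s_a(i)=1}\beta_i$. Its residues can only lie on the subspaces $\Pi_{ij}=\{\beta_i=\beta_j=0\}$ with $s_b(i)\ne s_b(j)$. At the generic point of $\Pi_{ij}$ the divisor $Z$ is regular, and both $\beta_i$ and $\beta_j$ are uniformizers. Hence $c_Z$ has a residue, of order $2$, exactly on the $\Pi_{ij}$ with
\begin{equation}\label{eEdges}
s_a(i)\ne s_a(j)\quad\text{and}\quad s_b(i)\ne s_b(j).
\end{equation}

The components of $D$ correspond to the embeddings of $F$, that is, to the values taken by $s_as_b$. Each has an equation $w+\bar w=0$. Here $w$ and $\bar w$ are the products of the $\beta_i$ with the given value of $s_as_b$ and with $s_a=1$ and $s_a=-1$, respectively. On this component $v=w/\sqrt a$. The same computation shows that $c_D$ has a residue of order $2$ exactly on the $\Pi_{ij}$ for which $s_as_b(i)=s_as_b(j)$ and $s_a(i)\ne s_a(j)$. This is condition \eqref{eEdges}, and the claim follows.

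By (B1), there is a class $\Al\in\Br(k(\Af))[4]$ whose residues are $c_Z+c_D$. Take $S$ large enough to contain $S_1$, $p_0$, the primes ramified in $N$, and the primes at which $\xi_0$ or $\eta_0$ is not a unit. We also require that $\Al$ extends to the complement of $Z\cup D$ over the ring of $S$-integers.

\medskip\noindent\emph{Step 2: the cell.} Choose $\beta_*$ close to $1$ at the places in $S_1$ and at those ramified in $N$. At the other places above $S$ let it be a unit, except that it has valuation $-1$ at $\pp_0$. These are open conditions, so we may also require that each component of $\beta_*$ lies outside $Z\cup D$. If $k=\FF_q(t)$, we take $H$ to be a $4[N:k]$-th power. For a small cell, every $\beta\in\BB$ is then admissible. By Artin reciprocity for the cyclic extension $N/L$, the Frobenius element of $\pp$ is $\sigma$.

\medskip\noindent\emph{Step 3: the places outside $S$.} Let $\beta\in\BB$, and let $\psi$ be the character of Section \ref{sMove}. The element $\gamma=x+\sqrt n$ has norm $bz^2\neq0$, so \eqref{ePair} applies to $\psi$ and $\gamma$.

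Let $\ell\notin S$. Since $\ord_\ell\Norm_{L/k}\beta\le1$, at most one of the coordinates $\beta_i$ vanishes modulo $\ell$. If $\ell\mid z$, then by the equation of $Z$ none of them vanishes. In that case $\ell$ splits in $E$, and its term in $\cc(\gamma)$ is $\ord_\ell(z)[\fl]$, where $\fl=(\ell,x+\sqrt n)$. Since $\sqrt n\equiv-x\bmod\fl$, the value $\psi(\fl)$ is the Frobenius element of $c_Z$ at the point $\beta\bmod\ell$. If $\ell\nmid z$, then $\ell$ does not contribute to $\cc(\gamma)$.

Consider the henselian local ring of $\Af$, taken over the $S$-integers, at the closed point $\beta\bmod\ell$. Over its fraction field we have
\[
\Al=(\tilde c,z)+\sum_{\qq\mid\ell,\ \qq\mid u(\beta)}\operatorname{cores}_\qq(u,v).
\]
Here $\tilde c$ is the unramified character with Frobenius value $\psi(\fl)$ if $\ell\mid z(\beta)$, and $\tilde c=0$ otherwise. The corestriction is from the finite \'etale extension of the ring determined by the prime $\qq$ of $F$, in which $v$ is a unit. Indeed, both sides have the same residues along $Z$ and $D$ and no other residues, so they agree by (B2). Evaluating at $\beta$ gives
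\[
\exp\bigl(2\pi i\inv_\ell\Al(\beta)\bigr)=i^{\,\ord_\ell(z)\psi(\fl)}\prod_{\qq\mid\ell,\ \qq\mid u}\leg v\qq^{\ord_\qq u}.
\]
Let $\cc_S(\gamma)$ be the part of $\cc(\gamma)$ coming from $S$. The local invariants of $\Al(\beta)$ add up to zero, so
\begin{equation}\label{eLocal}
\langle a,b\rangle_p\,\kappa_{a,b}(\beta)=i^{\,\psi(\cc_S(\gamma))}\prod_{\ell\in S}\exp\bigl(-2\pi i\inv_\ell\Al(\beta)\bigr).
\end{equation}

\medskip\noindent\emph{Step 4: the places in $S$.} Each $\inv_\ell\Al$ is locally constant on the $k_\ell$-points outside $Z\cup D$. The divisors $Z$ and $D$ are cones, and $H$ is a fourth power in $k_\infty$. So (B3), applied to the line through $\beta/H$, gives $\inv_\infty\Al(\beta)=\inv_\infty\Al(\beta/H)$.

The contribution of a finite $\ell\in S$ to $\psi(\cc_S(\gamma))$ is determined by the valuation of $x+\nu$ and by the fibre of \eqref{eTorsor} at the points $(\beta,\nu)\in\Af'(k_\ell)$. Since $z\ne0$, these data are also locally constant in $\beta$. Hence, on a small cell, the right-hand side of \eqref{eLocal} is independent of $\beta$ and $H$.
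\end{proof}

Suppose now that $\rk_8\C(dp_0)\ge1$, so that $2\le|U|\le|V|$. The terms of \eqref{eRank} with $a=1$ or $b=1$ are equal to $1$. Lemma \ref{lConst} and Proposition \ref{pAlg} therefore give, for all $\beta\in\BB$,
\begin{equation}\label{eKey}
2^{\rk_{16}\C(dp)}-\mu=\frac1{|V|}\sum_{a\ne1}\sum_{b\ne1}\varepsilon_{a,b}\,\kappa_{a,b}(\beta),\qquad\text{where }\ \mu=1+\frac{|U|-1}{|V|}.
\end{equation}
Note that $1<\mu<2$. We shrink the cell so that Proposition \ref{pIneq} applies to every pair $(a,b)$.

\section{Proof of Theorem \ref{tBias}}
By Lemma \ref{lEight}, there is a prime $p_0\notin S_1$ that splits completely in $L_d$ and has $\rk_8\C(dp_0)\ge1$. Apply Section \ref{sAlg} with $N=L=L_d$, and let $S$ contain the primes below $T$. For every $p$ we have
\[
e(p)\bigl(2^{\rk_{16}\C(dp)}-\mu\bigr)\ge\min(\mu-1,\,2-\mu)>0 .
\]
Put $\alpha_\beta=\Phi(\beta/H)e(p)$. By \eqref{eCount} and \eqref{eKey}, for every large $X$ there is a pair $(a,b)$ with
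\[
\Bigl|\sum_{\beta\in\BB}\alpha_\beta\kappa_{a,b}(\beta)\Bigr|\gg\frac X{\log X}.
\]
Apply Proposition \ref{pIneq} with $R=X^{1/2-\delta}$ for a small $\delta>0$. The term $RX^{3/2}=X^{2-\delta}$ is negligible, so $M\gg X^{5/8-\delta}$.

The extension $L/K$ is unramified outside $S$, so the norm maps $(\OO_L/\qq\OO_L)^\times$ onto $(\OO_K/\qq\OO_K)^\times$. Hence $\varphi\circ\Norm_{L/K}$ is non-trivial whenever $\varphi$ is. Lemma \ref{lHecke}, with $g(\pp)=e(p)$, now supplies the character $\chi$. \qed

\section{Proof of Theorem \ref{tMain} and its corollaries}
We may replace $N$ by $NL_d$, which is still unramified at $p_0$. Apply Section \ref{sAlg}, and let $\theta\in[1/2,5/8)$ be as in Hypothesis Z for the field $L$. Let $\chi$ be a Hecke character of $L$ of conductor $X^{O(1)}$ that ramifies at a finite prime. Its $L$-function is entire, and the explicit formula (see \cite[Chapter 5]{IK}, and \cite{Weil} for function fields) gives
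\[
\sum_{\Norm\pp\le X}\chi(\pp)\ll X^{\theta+\epsilon}.
\]
The primes of degree greater than one contribute only $O(X^{1/2})$. Take $\alpha_\beta=\Phi(\beta/H)$. Lemma \ref{lHecke} with $g=1$ gives $M\ll X^{\theta+\epsilon}$. Proposition \ref{pIneq} with $R=X^{(4\theta-1)/3}$ then yields, for all non-trivial $a$ and $b$,
\begin{equation}\label{eCancel}
\sum_{\beta\in\BB}\Phi(\beta/H)\kappa_{a,b}(\beta)\ll X^{\frac{7+8\theta}{12}+\epsilon}=o\Bigl(\frac X{\log X}\Bigr).
\end{equation}
By \eqref{eKey}, the mean of $2^{\rk_{16}\C(dp)}$ over $\BB$, with the weights $\Phi(\beta/H)$, tends to $\mu$. The quantity being averaged is either $1$ or lies between $2$ and $|U|$. Since $1<\mu<2$, both cases carry a proportion of the weight that is bounded away from zero. Each $p$ arises from $O(1)$ elements of $\BB$, so \eqref{eCount} gives $\gg X/\log X$ primes of each kind with norm at most $X$. This proves Theorem \ref{tMain}.

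For Corollaries \ref{cFF} and \ref{cQ}, let $N$ be a supposed governing field. By Lemma \ref{lEight}, any prime $p_0\notin S_1$ that splits completely in $NN_d$ satisfies the assumptions of Theorem \ref{tMain}. The conclusion of that theorem contradicts the choice of $N$. So Hypothesis Z fails for $L$, which is impossible if $k=\FF_q(t)$. In that case $p_0$ and the primes $p$ that we produced have even degree. If $\deg d$ is odd, then $\C(dp)$ and $J(\FF_q)$ therefore have the same $16$-rank. \qed

\section{Proof of Theorem \ref{tPell}}
Take $d=2$. Let $N$ be any finite Galois extension of $\Q$ containing $N_d$, and let $p_0$ be an odd prime that splits completely in $N$. For $\beta\in\BB$ we have $p\equiv1\bmod8$, and the $2$-part of $A=\C(2p)$ is cyclic of order at least $8$. Thus $U=\{1,2\}$ and $V=\{\pm1,\pm2\}$. The ordinary class group is $A/\langle t_{-1}\rangle$, and $x^2-2py^2=-1$ is solvable exactly when $t_{-1}=0$.

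By Proposition \ref{pAlg} and \eqref{eCancel}, the sign $\langle2,b\rangle_p$ has weighted mean $o(1)$ for $b=-1$, $2$ and $-2$. Hence the pair $(\langle2,-1\rangle_p,\langle2,2\rangle_p)$ takes each of its four values with limiting weight $1/4$.

If the value is $(1,-1)$, then $t_2$ is the element of order $2$ in $A$, and $t_{-1}\ne t_2$. So $t_{-1}=0$, the equation is solvable, and the ordinary class number is divisible by $8$. If $\langle2,-1\rangle_p=-1$, then $t_{-1}\ne0$ and $\rk_{16}A=0$. So the equation is not solvable, and the ordinary class number is $4$ modulo $8$. Both cases have positive lower density among the primes that split completely in $N$. Therefore $N$ governs neither invariant. \qed

\end{document}
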